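\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,slashed,geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\p}{\partial}
\newcommand{\om}{\omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\te}{\theta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ud}{\,\mathrm d}

\begin{document}
\title[Generic scattering for wave maps]{Generic scattering for energy-critical wave maps below the energy of stable harmonic spheres}
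\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study wave maps from $\R^{1+2}$ into an arbitrary closed Riemannian manifold, without symmetry. Sterbenz and Tataru proved that all solutions scatter below the least energy of a nonconstant harmonic sphere. We prove that an open and dense set of data scatters below the least energy of a \emph{stable} nonconstant harmonic sphere. In particular, scattering is generic at every energy for the spheres $\bS^m$ with $m\ge3$, for compact Lie groups, and for manifolds of positive isotropic curvature. We show that an arbitrarily small change of the initial velocity forces an unstable bubble to emit a fixed amount of radiation, and that this radiation can never be reabsorbed.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting of the problem and main results}

Let $M\subset\R^d$ be a closed connected submanifold. Let $\Pi(p)$ be the orthogonal projection onto $T_pM$, and let $A(p)$ be the second fundamental form, extended to $\R^d\times\R^d$ by means of $\Pi(p)$. A wave map $u:\R^{1+2}\to M$ is a solution of
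\begin{equation}\label{WM}
\Box u=A(u)(\p^\alpha u,\p_\alpha u),\qquad (u,\p_tu)|_{t=0}=(u_0,u_1),
\end{equation}
where $\Box=\p^\alpha\p_\alpha=\p_t^2-\Delta$. The conserved energy
\[
E(u)=\frac12\int_{\R^2}\big(|\p_tu|^2+|\nabla u|^2\big)\ud x
\]
is scale invariant. We denote by $\cD$ the set of smooth data such that $u_0$ is constant and $u_1=0$ outside a compact set, and we identify a datum with its solution. We give $\cD$ the topology of the energy space, defined by the distance
\[
\|\nabla(u_0-w_0)\|_{L^2}+\|u_1-w_1\|_{L^2}+\|u_0-w_0\|_{L^2(|x|\le1)}.
\]
The set $\cD$ is dense in the energy space \cite{ScU}. Following \cite{ST2}, we say that $u$ \emph{scatters} forward in time if it is smooth on $[0,\infty)\times\R^2$ and has finite norm there in the dispersive space $S$ of \cite{ST1}. Such a solution behaves like a linear wave after a renormalization.

Small data scatter by the work of Tao \cite{Tao} and Tataru \cite{Tat}. For large data the obstruction comes from finite-energy harmonic maps $\R^2\to M$. These extend to $\bS^2$ by \cite{SU}, and we call them harmonic spheres. Sterbenz and Tataru \cite{ST1,ST2} proved that a solution which does not scatter forms a bubble modelled on a nonconstant harmonic sphere. Hence all solutions scatter below the least energy $E_0(M)$ of such a sphere. See \cite{KS} for hyperbolic targets, and \cite{LO} for a refinement involving the degree.

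Above this threshold singularities occur. For $M=\bS^2$ they were constructed in \cite{KST,RS,RR}, and Colbrook \cite{Co} has recently constructed them for large classes of targets, with stable or unstable bubbles. Soliton resolution describes all equivariant maps into $\bS^2$ \cite{DKMM,JL}; partial results without symmetry are in \cite{Gr,DJKM}. Starting from soliton resolution, Jendrej, Yin and Zhao \cite{JYZ} proved that blow-up places a restriction on the radiation: in equivariance classes $k\ge2$ it cannot be smooth.

These results leave open what a typical large solution does. We answer this question when the bubbles are unstable. Here too the obstruction lies in the radiation, but it concerns its energy instead of its regularity. A harmonic sphere is \emph{stable} if the second variation of its energy is nonnegative. Set
\[
E_s(M)=\inf\{E(\om):\ \om\text{ is a nonconstant stable harmonic sphere in }M\},
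\]
with $\inf\emptyset=\infty$.

\begin{thm}\label{thm:main}
Let $M$ be any closed connected Riemannian manifold. There is an open and dense subset of $\{u\in\cD:E(u)<E_s(M)\}$ all of whose elements are global and scatter in both time directions. The same statement holds within the set of data with any prescribed initial position $u_0$.
\end{thm}

\begin{cor}\label{cor:main}
An open and dense subset of $\cD$ consists of global scattering solutions, with no restriction on the energy, if $M$ is one of the following:
\begin{enumerate}
\item a round sphere $\bS^m$, $m\ge3$;
\item a compact Lie group with a bi-invariant metric, or a compact symmetric space with $\pi_2(M)=0$;
\item a manifold of dimension at least four with positive isotropic curvature;
\item a three-manifold with positive Ricci curvature.
\end{enumerate}
\end{cor}

Indeed, $E_s(M)=\infty$ in cases (1)--(3) by \cite{Le}, \cite{BRS} and \cite{MM} respectively. In case (4) the unit normal field decreases the area of any branched minimal sphere, and for spheres the indices of area and energy agree \cite{EM}.

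\begin{rem}
The exceptional set cannot be removed. The solutions of \cite{RR} blow up inside an equator of $\bS^m$, and every target in (4) admits blow-up from data in $\cD$ by \cite[Theorem 1.1]{Co}. Corollary~\ref{cor:main} shows that all blow-up solutions, together with all global solutions that retain a soliton, form a nowhere dense set.
\end{rem}

\begin{rem}
The threshold cannot be raised in general. For $M=\bS^2$ we have $E_s=E_0=4\pi$. Data of degree one have energies arbitrarily close to $4\pi$, they form an open set, and their degree prevents scattering. For this target Theorem~\ref{thm:main} adds nothing to \cite{ST2}. We also make no claim about topologies stronger than that of the energy space.
\end{rem}

\begin{rem}
The fact that an unstable mode sends energy outward belongs to the channel of energy method of Duyckaerts, Kenig and Merle \cite{DKM}. Jia, Liu, Schlag and Xu \cite{JLSX1,JLSX2} used it to show that convergence to an unstable steady state is non-generic for the defocusing critical wave equation with a potential. That is the closest precedent for our argument. Perturbing the data outside the past of a singular point goes back to Christodoulou \cite{Ch}. Removing unstable singularities in finitely many steps is an idea of Colding and Minicozzi \cite{CM}.
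\end{rem}

\subsection{Strategy of the proof}

Suppose that $u$ does not scatter. By \cite{ST2} it is close to a harmonic sphere $\om$ in a sequence of small spacetime regions, and $\om$ is unstable. We know nothing about $u$ outside these regions except that its energy is bounded.

The main tool is a transport estimate for the radiation carried by a thin layer of light cones. It uses only the energy and the flux, so it applies whatever else the solution contains. It is proved by testing the equation against a vector field which is almost parallel along the generators of each cone.

We use this estimate twice. First, we change the initial velocity just outside the past of the bubble, so that a small incoming wave reaches the bubble and excites its most unstable mode. We cannot exclude that other energy is deflected toward the bubble on the way. We therefore send the wave through a narrow sector of small flux, and we show that the deflected energy has a smaller effect on the unstable mode than the wave itself.

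The mode then grows to a size independent of the perturbation and emits an outgoing shell of radiation. By the transport estimate, this shell keeps a definite amount of energy for as long as the solution exists. So the number of shells is bounded in terms of the energy, and a datum with a locally maximal number of shells must scatter. The perturbation might also cause an earlier singularity elsewhere. We show that this increases the energy of the radiation at the blow-up time by a definite amount, so that it too can happen only finitely often.

Section~\ref{sec:pre} collects preliminaries, and Section~\ref{sec:transport} proves the transport estimate. In Section~\ref{sec:kick} we excite the unstable mode, and in Section~\ref{sec:emit} we show that it radiates. Section~\ref{sec:proof} concludes the proof.

\subsection{Notation}

We fix a finite number $E_1<E_s(M)$ and consider only data with $E(u)<E_1$. A constant is \emph{universal} if it depends only on $M$ and $E_1$. Implicit constants are universal unless we say otherwise.

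We write $x=r\te$ with $\te\in\bS^1$, and $\la x\ra=(1+r^2)^{1/2}$. We set
\[
\p=(\p_t,\nabla),\qquad \slashed\p=r^{-1}\p_\te,\qquad \bar\p_\pm=(\p_t\pm\p_r,\slashed\p).
\]
The scalar products of $\R^d$ and of $L^2$ are denoted by a dot and by $\la\cdot,\cdot\ra$. The covariant derivative of a tangent field along a map is $D=\Pi\p$. The causal past and future of a set are denoted by $J^-$ and $J^+$.

\section{Preliminaries}\label{sec:pre}

\subsection{Cauchy theory}

\begin{thm}[{\cite{Tat}, \cite[Theorem 1.1]{ST1}}]\label{thm:small}
There is $\eps_0>0$ such that every $u\in\cD$ with $E(u)\le3\eps_0$ is global and smooth, and $\|u\|_S\lesssim1$. In particular, since the norm of $S$ contains the Strichartz norms, the Littlewood--Paley pieces of $u$ satisfy $\|P_ku\|_{L^6_tL^\infty_x}\lesssim2^{-k/6}$.
\end{thm}

For $u\in\cD$, let $\cU(u)$ be the set of points $p\in[0,\infty)\times\R^2$ such that \eqref{WM} has a smooth solution near $J^-(p)\cap\{t\ge0\}$. This set is open, it contains the past of each of its points, and the solution is unique on it. The lifespan $T_+(u)$ is the first time at which some point fails to be in $\cU(u)$. If $T_+(u)<\infty$, the \emph{energy of the radiation} is
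\[
E^*(u)=\frac12\int_{\{x:\,(T_+,x)\in\cU(u)\}}|\p u(T_+,x)|^2\ud x\le E(u).
\]

Suppose that data are smooth near a closed disc and have energy less than $\eps_0$ on it. Then they extend to an element of $\cD$ with energy less than $3\eps_0$. To see this, reflect the position in a slightly larger circle, make it constant near infinity, smooth it, and cut off the velocity. Theorem~\ref{thm:small} and finite speed of propagation thus give two facts, valid in any inertial coordinates.

\smallskip
\noindent(C) If $J^-(p)\setminus\{p\}\subset\cU(u)$, and the energy on some time section of $J^-(p)$ is less than $\eps_0$, then $p\in\cU(u)$.

\smallskip
\noindent(H) If the energy of $u(0)$ on $B(0,2)$ is less than $\eps_0$, then $\int_0^1\|u(t)\|_{C^{1/8}(B(0,1))}\ud t\lesssim1$.

\smallskip
The next lemma is a form of the weak--strong estimate of Struwe \cite{St}.

\begin{lem}\label{lem:stab}
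Let $U$ be a smooth wave map on a compact truncated backward cone $\cK$. Let $u_n$ be wave maps, smooth near the base of $\cK$, whose data converge there to those of $U$ in $H^1\times L^2$. Then $u_n$ is smooth on $\cK$ for large $n$. Moreover $(u_n,\p u_n)\to(U,\p U)$ in $L^2$ on each spacelike planar section of $\cK$, uniformly on the sections parallel to the base.
\end{lem}

\begin{proof}
For $h=u_n-U$ we have $\Box h=A(u_n)(\p^\alpha h,\p_\alpha h)+O_U(|h|+|\p h|)$. Since $A(u_n)$ takes normal values, $h_t\cdot A(u_n)=-U_t\cdot A(u_n)$. Hence $|h_t\cdot\Box h|\lesssim_U|h|^2+|\p h|^2$. The energy identity and Gronwall's inequality give the convergence for as long as $u_n$ is smooth, and (C) then excludes a first singular point in $\cK$.
\end{proof}

It follows that $T_+$ is lower semicontinuous on $\cD$. One applies the lemma on a large cone, and (C) in the far region, where the energy is small.

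\subsection{Bubbling}

\begin{thm}[{\cite[Theorems 1.2, 1.3 and 1.5]{ST2}}]\label{thm:ST}
Suppose that $u\in\cD$ does not scatter forward in time. Then there are points $(t_n,x_n)$ with $t_n<T_+$ and scales $\lambda_n$ such that $u(t_n+\lambda_nt,x_n+\lambda_nx)$ converges strongly in $H^1_{\rm loc}$ to a Lorentz transform of a nonconstant harmonic sphere $\om$. Moreover,
\begin{equation}\label{eq:param}
\begin{aligned}
&(t_n,x_n)\to(T_+,x_*)\notin\cU(u),\quad \frac{\lambda_n}{T_+-t_n}\to0&&\text{if }T_+<\infty,\\
&t_n\to\infty,\quad \limsup\frac{|x_n|}{t_n}<1,\quad\frac{\lambda_n}{t_n}\to0&&\text{if }T_+=\infty.
\end{aligned}
\end{equation}
\end{thm}

A boost with velocity $b$ multiplies the energy of a harmonic sphere by $(1-|b|^2)^{-1/2}$. Hence $E_0(M)\le E(\om)\le E_1$, and the speed of the bubble is at most a universal number $\beta_0<1$. We set $\beta=(1-\beta_0)/2$.

A \emph{frame} is a map $\Phi(t,x)=(t_0,x_0)+\lambda\Lambda(t,x)$, where $\Lambda$ is a boost of speed at most $\beta_0$. We call $(t_0,x_0)$ its vertex and $\lambda$ its scale. In a frame, the original time is an increasing affine function of
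\[
\tau=t+b\cdot x,\qquad |b|\le\beta_0.
\]
Suppose that the wave map $w=u\circ\Phi$ is smooth between two level planes of $\tau$. Then $\int|\p w|^2\ud x\lesssim1$ on each level plane in this slab. By the energy identity, the energy flux of $w$ through any achronal surface in the slab is also $O(1)$.

After a fixed rescaling we may assume that $\|\nabla\om\|_{L^\infty}=1$ in Theorem~\ref{thm:ST}. Convergence in $H^1_{\rm loc}$ on a time slab gives, for a subsequence, convergence on almost every time slice. We apply Lemma~\ref{lem:stab} in both time directions, first before and then after the boost. This yields frames $\Phi_n$, with vertices $(t_n,x_n)$ and scales $\lambda_n$, such that
\begin{equation}\label{eq:conv}
\big(u\circ\Phi_n,\p_t(u\circ\Phi_n)\big)\to(\om,0)\quad\text{in }C_{\rm loc}(\R;H^1_{\rm loc}\times L^2_{\rm loc}).
\end{equation}

\subsection{The linearized operator}

Let $\om$ be a harmonic sphere with $|\nabla\om|\le1$. Elliptic regularity gives universal bounds for all derivatives of $\om$. Smoothness at infinity gives $|\nabla^k\om|\lesssim_{\om,k}\la x\ra^{-1-k}$. On tangent fields along $\om$, the second variation and the Jacobi operator are
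\[
Q(X)=\int|\nabla X|^2-\Delta\om\cdot A(\om)(X,X)\ud x=\la\mathcal JX,X\ra,\qquad \mathcal JX=-\Pi(\om)\Delta X-WX,
\]
where $W$ is symmetric and $|W|\lesssim|\nabla\om|^2$. The essential spectrum of $\mathcal J$ in $L^2(\R^2)$ is $[0,\infty)$. The form $Q$ is conformally invariant and points have zero capacity. Hence the number of negative eigenvalues equals the index of $\om$ on $\bS^2$, which is finite. If $\om$ is unstable, we denote the lowest eigenvalue by $-\mu(\om)^2$, with $\mu(\om)>0$.

\begin{lem}\label{lem:mu}
There is a universal $\mu_0>0$ such that $\mu_0\le\mu(\om)\lesssim1$ whenever $E(\om)\le E_1$ and $\|\nabla\om\|_{L^\infty}=1$.
\end{lem}

\begin{proof}
The upper bound follows from $|W|\lesssim1$. Take any sequence $\om_j$ of such maps, translated so that $|\nabla\om_j(0)|=1$. A subsequence converges in $C^\infty_{\rm loc}$ to a nonconstant harmonic sphere of energy at most $E_1<E_s(M)$. Its second variation is negative on some compactly supported field $X$. Testing with $\Pi(\om_j)X$ shows that $\liminf\mu(\om_j)>0$ along the subsequence.
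\end{proof}

The following lemma is proved in Appendix~\ref{app:far}.

\begin{lem}\label{lem:far}
Let $0\ne Y\in L^2$ satisfy $\mathcal JY=-\mu^2Y$ with $\mu>0$, and set $Z=\sqrt r\,e^{\mu r}Y$. There is a nonzero $g\in H^1(\bS^1;T_{\om(\infty)}M)$, called the far field of $Y$, such that
\[
|Y|+|\nabla Y|\lesssim\la x\ra^{-1/2}e^{-\mu r},\qquad
\int_R^{R+1}\!\!\int_{\bS^1}|Z-g|^2+|\p_rZ|^2\ud\te\ud r\lesssim\frac1R\quad(R\ge1).
\]
The constants depend on $\om$ and $Y$.
\end{lem}

We next record the equations for $h=w-\om$, where $w$ is a smooth wave map. Write $h=h^\top+h^\perp$ for the tangent and normal parts at $\om$, and set
\begin{equation}\label{eq:null}
q(h)=\sum_{a,a'=1}^d|\p^\alpha h^a\p_\alpha h^{a'}|,\qquad\text{so that}\qquad q(h)\lesssim|\p h||\bar\p_\pm h|.
\end{equation}

\begin{lem}\label{lem:h}
We have
\begin{gather}
h^\perp=\tfrac12A(\om)(h^\top,h^\top)+O(|h|^3),\qquad|\nabla h^\perp|\lesssim|h|(|h|+|\nabla h|),\label{eq:perp}\\
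\tfrac12\p_t|\p h|^2-\operatorname{div}(h_t\cdot\nabla h)=\Delta\om\cdot h_t=O(|\nabla\om|^2|h||h_t|),\label{eq:energy}\\
|\Box h|\lesssim q(h)+|\nabla\om||\nabla h|+|\nabla\om|^2|h|.\label{eq:box}
\end{gather}
For every smooth compactly supported tangent field $X$ along $\om$,
\begin{equation}\label{eq:weak}
|\la h_{tt},X\ra+\la h,\mathcal JX\ra|\lesssim\int|X||h|\,q(h)+\big(|\nabla\om|+|\nabla^2\om|\big)\big(|X|+|\nabla X|\big)|h|\big(|h|+|\nabla h|\big)\ud x.
\end{equation}
\end{lem}

\begin{proof}
The map $(p,p')\mapsto(I-\Pi(p))(p'-p)$ vanishes to second order on the diagonal of $M\times M$, and Taylor's formula gives \eqref{eq:perp}. The identity in \eqref{eq:energy} follows from $h_t=w_t$ and $w_t\cdot\Box w=0$. The bound in \eqref{eq:energy} holds because $\Delta\om$ is normal at $\om$ while $h_t$ is tangent at $w$. Next,
\[
\Box h=A(w)(\p^\alpha h,\p_\alpha h)-2A(w)(\nabla\om,\nabla h)-\big(A(w)-A(\om)\big)(\nabla\om,\nabla\om),
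\]
which gives \eqref{eq:box}. Multiply this formula by $X$. In the first two terms we use $X\cdot A(w)=O(|X||h|)$. By the Weingarten formula, the last term gives $WX\cdot h+O(|X||\nabla\om|^2|h|^2)$. Finally, $\la\Delta h,X\ra=\la h,\Pi(\om)\Delta X\ra+\la h^\perp,(\Delta X)^\perp\ra$, and the last product is bounded by the right side of \eqref{eq:weak}.
\end{proof}

\section{Transport of radiation along light cones}\label{sec:transport}

We work in a frame and set $v=t+r$. Let $K$ be large, $1\le L\le\sqrt K$ and $T\ge100K$. For $v\in[0,L]$, let $\Gamma_v$ be the part of the cone $t+r=v$ between the planes $t=-K$ and $\tau=-T$. It is given by
\[
K+v\le r\le R_v(\te):=\frac{T+v}{1-b\cdot\te},
\]
and it lies in the slab $-T\le\tau\le-\beta K$. Let $p_v(\te)$ be its point with $r=R_v(\te)$. The vector field
\[
\mathsf N=\p_t+\p_r-(\p_\te\log R_v)\,\slashed\p
\]
has bounded coefficients, and $\mathsf N\tau=(1-|b|^2)/(1-b\cdot\te)\simeq1$.

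The test fields are supplied by the next lemma, proved in Appendix~\ref{app:frames}. It does not require the energy to be small.

\begin{lem}\label{lem:section}
Let $\Gamma=\{\rho_0\le\rho\le\rho_1(\te)\}\subset\R\times\bS^1$, where $\rho_0$ is large, $\rho_1$ is smooth, $\rho_1\ge\rho_0+3$ and $|\rho_1'|\lesssim1$. Let $U:\Gamma\to M$ be smooth with $\int_\Gamma|\nabla U|^2\lesssim1$, and let $\|g\|_{H^1(\bS^1;\R^d)}\le1$. There is a tangent field $s\in H^1(\Gamma)$ along $U$ such that $|s|\lesssim1$,
\[
\|s(\rho_0)-\Pi(U(\rho_0))g\|_{L^2(\bS^1)}\lesssim e^{-\rho_0/16},
\]
and, with norms in $L^2(\Gamma\cap\{a\le\rho\le a+1\})$,
\[
\|D_\rho s\|+e^{-a/2}\|D_\te s\|\lesssim e^{-a/16}\qquad\text{for all }a\ge\rho_0.
\]
\end{lem}

\begin{prop}\label{prop:transport}
There are universal constants $K_0,C_1$ with the following property. Let $K\ge K_0$, let $w=u\circ\Phi$ be smooth for $-T\le\tau\le-\beta K$, and let $\|g\|_{H^1}\le1$. For each $v\in[0,L]$ there is a function $G_v(\te)\in T_{w(p_v(\te))}M$, constructed from $g$ and $w|_{\Gamma_v}$ alone, such that $|G_v|\lesssim1$ and
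\begin{equation}\label{eq:transport}
\Big|\int\big(\sqrt r\,(w_t+w_r)\big)(-K,(K+v)\te)\cdot g\ud\te-\int\big(\sqrt r\,\mathsf Nw\big)(p_v(\te))\cdot G_v\ud\te\Big|\le e(v),
\end{equation}
where $\int_0^Le(v)\ud v\le C_1LK^{-1/16}$. Moreover,
\begin{equation}\label{eq:G}
\|G_v-G_0\|_{L^2}^2+\big\||G_0|-|\Pi(w(-K,K\,\cdot))g|\big\|_{L^2}\lesssim K^{-1/16}.
\end{equation}
\end{prop}

\begin{proof}
Put $\rho=\log r$, $U_v(\rho,\te)=w(v-r,r\te)$ and $\Psi_v=\sqrt r\,(w_t+w_r)(v-r,r\te)$. The Dirichlet integral of $U_v$ is twice the flux through $\Gamma_v$, so it is $O(1)$. For $j\ge0$, let $\Gamma_{v,j}$ be the part of $\Gamma_v$ where $e^jK\le r\le e^{j+1}K$. The union of the sets $\Gamma_{v,j}$ over $v$ lies in a $\tau$-interval of length $O(e^jK)$. Since $|\Psi_v|^2\ud\rho\ud\te=r^{-1}|w_t+w_r|^2\ud x$, the energy bound gives
\begin{equation}\label{eq:Psi}
\int_0^L\|\Psi_v\|_{L^2(\Gamma_{v,j})}^2\ud v\lesssim1,\qquad\int_0^L\|\p_vU_v\|^2_{L^2(\Gamma_{v,j})}\ud v\lesssim\frac1{e^jK}.
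\end{equation}
Here and below the measure on $\Gamma_v$ is $\mathrm d\rho\ud\te$.

In these coordinates the equation $\Pi(w)\Box w=0$ reads
\[
\Pi(U_v)\Big[\p_\rho\Psi_v+e^{-\rho/2}\big(\p_\te^2U_v+\tfrac12\p_\rho U_v\big)\Big]=0.
\]
Let $s_v$ be given by Lemma~\ref{lem:section}, and let $G_v$ be its trace on $r=R_v(\te)$. The vectors $\Psi_v$, $\p_\te U_v$ and $s_v$ are tangent. Dropping the index $v$, we obtain
\[
\p_\rho(\Psi\cdot s)+\p_\te\big(e^{-\rho/2}\p_\te U\cdot s\big)=\Psi\cdot D_\rho s+e^{-\rho/2}\big(\p_\te U\cdot D_\te s-\tfrac12\p_\rho U\cdot s\big).
\]
Integrate over $\Gamma_v$. The outer boundary term is the second integral in \eqref{eq:transport}. On the inner boundary we replace $s$ by $\Pi(U)g$ and use $\Psi\cdot\Pi(U)g=\Psi\cdot g$. This proves \eqref{eq:transport} with
\[
e(v)=CK^{-1/16}\Big(\|\Psi_v|_{r=K+v}\|_{L^2(\bS^1)}+\sum_{j\ge0}e^{-j/16}\big(1+\|\Psi_v\|_{L^2(\Gamma_{v,j})}\big)\Big).
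\]
The bound on $\int e$ follows from \eqref{eq:Psi} and from the energy bound on the annulus $\{t=-K,\ 0\le v\le L\}$.

The second term in \eqref{eq:G} is estimated by integrating $\big|\p_\rho|s_0|\big|\le|D_\rho s_0|$. For the first term, note that $\p_\rho s_v=D_\rho s_v+A(U_v)(\p_\rho U_v,s_v)$. The scalar product of a unit normal vector at $U_v$ with $s_0$ is $O(|U_v-U_0|)$, and the same holds with $v$ and $0$ exchanged. Hence, for $K+v\le r\le R_0(\te)$,
\[
\big|\p_\rho|s_v-s_0|^2\big|\lesssim|D_\rho s_v|+|D_\rho s_0|+|U_v-U_0|\big(|\p_\rho U_v|+|\p_\rho U_0|\big).
\]
By Lemma~\ref{lem:section} and \eqref{eq:Psi}, the integral of the right side is $O(K^{-1/16}+\sqrt{L/K})$. The remaining parts of $\Gamma_0$ and $\Gamma_v$ have $\rho$-length $O(L/K)$, so across them $s_0$ and $s_v$ change by $O(\sqrt{L/K})$ in $L^2(\bS^1)$. Finally, the energy bound at $t=-K$ gives $\|w(-K,(K+v)\,\cdot)-w(-K,K\,\cdot)\|_{L^2(\bS^1)}\lesssim\sqrt{L/K}$. So the inner traces of $s_v$ and $s_0$ differ by $O(K^{-1/16})$. Since $L\le\sqrt K$, this proves \eqref{eq:G}.
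\end{proof}

We measure outgoing radiation by
\[
I_K(w)=\sup_{\|g\|_{H^1}\le1}\Big|\int_0^1\!\!\int\big(\sqrt r\,(w_t-w_r)\big)(K,(K+v)\te)\cdot g\ud\te\ud v\Big|.
\]
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:Ibound}
I_K(w)\lesssim\|\p w(K)\|_{L^2(K\le r\le K+1)}.
\end{equation}

\begin{cor}\label{cor:persist}
Let $K\ge K_0$ and $T\ge100K$. Suppose that $w=u\circ\Phi$ is smooth for $\beta K\le\tau\le T$ and that $I_K(w)>2C_1K^{-1/16}$. Then
\[
\int_{\{\tau=T,\ 0\le r-t\le1\}}|\p w|\ud x\gtrsim K^{-1/16}\sqrt T.
\]
\end{cor}

\begin{proof}
Apply \eqref{eq:transport} to $w(-t,x)$ with $L=1$. On the set of integration we have $r\simeq T$ and $\mathrm dx\simeq T\ud v\ud\te$.
\end{proof}

\section{Excitation of the unstable mode}\label{sec:kick}

In this section $u\in\cD$ does not scatter forward in time, and $\om$, $\Phi_n$ are as in \eqref{eq:conv}. \emph{Implicit constants may depend on $\om$, while constants denoted by $C$ are universal.} Let $Y_1,\dots,Y_\ell$ be an orthonormal basis of eigenfields for the negative spectrum of $\mathcal J$. We write $\mathcal JY_i=-\mu_i^2Y_i$, where $\mu=\mu_1\ge\dots\ge\mu_\ell>0$, and we let $Z_i$ and $g_i$ be as in Lemma~\ref{lem:far}.

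\subsection{The perturbation}

Let $\sigma\to0$ along a sequence, and set
\[
L=(\log\sigma)^2,\qquad K=\sigma^{-100},\qquad\cK=\{t\ge-K,\ v\le L\},\qquad B_t=\{r\le L-t\}.
\]
In this section $\|\cdot\|$ is the norm of $L^2(B_t)$. For each $\sigma$ we choose $n$, we write $\bar u=u\circ\Phi_n$, and we let $\tau=-T$ be the initial plane. We take $n$ so large that the following conditions hold.
\begin{enumerate}
\item[(i)] $T\ge100K$, and $\cK$ lies before the time $T_+(u)$. Also $K\lambda_n\le\sigma(T_+-t_n)$ if $T_+<\infty$, and $K\lambda_n\le\sigma t_n$ if $T_+=\infty$.
\item[(ii)] $\|(\bar u-\om,\bar u_t)(t)\|_{H^1\times L^2(B_t)}\le e^{-K^2}$ for $-K\le t\le L$.
\item[(iii)] The integral of $|\p\bar u|^2$ over $\{\tau=-T,\ 0\le v\le L\}$ is at most $e^{-K^2}$.
\end{enumerate}
Condition (iii) can be met by \eqref{eq:param}. In the original coordinates this set is an annulus. If $T_+<\infty$ its area tends to zero, and if $T_+=\infty$ it leaves every compact set.

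The function $g_1$ is continuous and nonzero, so $|g_1|\gtrsim1$ on a fixed arc. By the pigeonhole principle, this arc contains an arc $\Theta$ of length $\sigma^2$ such that
\begin{equation}\label{eq:sector}
\int_{\Gamma_0\cap\{\te\in3\Theta\}}|\bar\p_-\bar u|^2\ud x\lesssim\sigma^2.
\end{equation}
Here $k\Theta$ is the concentric arc of length $k\sigma^2$. Let $G_0$ be the function that Proposition~\ref{prop:transport} associates with $\bar u|_{\Gamma_0}$ and $g_1$; we extend that proposition to all $g\in H^1$ by homogeneity. Choose:
\begin{itemize}
\item a smooth function $G$ with $|G|\lesssim1$ and $\|G-G_0\|_{L^2}\le\sigma^3$;
\item $\zeta\in C_c^\infty(\Theta)$ with $0\le\zeta\le1$ and $\int\zeta=\sigma^2/2$;
\item a fixed $\varphi\in C_c^\infty(0,1)$ with $\varphi\ge0$ and $\int\varphi=1$.
\end{itemize}
Let $w$ be the wave map whose data on $\tau=-T$ are
\begin{equation}\label{eq:kick}
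w=\bar u,\qquad\p w=\p\bar u+f\,\p\tau,\qquad f=r^{-1/2}\varphi(v)\zeta(\te)\,\Pi(\bar u)G(\te).
\end{equation}
Then $w=u^\sigma\circ\Phi_n$, where $u^\sigma\in\cD$ has the same initial position as $u$. Since $\|f\|_{L^2}\lesssim\sigma$, scale invariance gives
\begin{equation}\label{eq:cost}
\|u_1^\sigma-u_1\|_{L^2}\lesssim\sigma.
\end{equation}
We have $w=\bar u$ outside $J^+(\operatorname{supp}f)$, and in particular for $v\le0$. In the rest of this section we assume that
\begin{equation}\label{eq:reg}
w\text{ is smooth for }-T\le\tau\le-\beta K.
\end{equation}
The other case is treated in Section~\ref{sec:proof}.

Let $h=w-\om$. Take smooth functions with $\chi_0^2+\tilde\chi_0^2=1$, where $\chi_0=1$ on $(-\infty,\frac14]$ and $\chi_0=0$ on $[\frac12,\infty)$. Set
\[
\chi=\chi_0\Big(\frac{r+\min(t,0)}L\Big),\qquad a_i=\la h,\chi Y_i\ra,\qquad\alpha_i^\pm=\la h_t\pm\mu_ih,\chi Y_i\ra.
\]
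By Lemma~\ref{lem:far},
\begin{equation}\label{eq:weight}
e^{-\mu_it}\big(|Y_i|+|\nabla Y_i|\big)\lesssim e^{-\mu_iv}\la x\ra^{-1/2}.
\end{equation}
When we compute with $e^{-\mu_it}\alpha_i^+$, the region $v\le0$ contributes $O(e^{CK-K^2})$ by (ii). Terms in which a derivative falls on $\chi$ contribute $O(K^Ce^{-\mu_iL/4})$. Both quantities are smaller than every power of $\sigma$, and we call them \emph{negligible}.

\begin{lem}\label{lem:arrival}
Let $\Sigma=\{t=-K,\ 0\le v\le L,\ \te\in2\Theta\}$. Then $w=\bar u$ in $\cK\setminus J^+(\Sigma)$, and $\|\p h(-K)\|\lesssim\sigma$. Along a subsequence,
\[
e^{\mu_iK}\alpha_i^+(-K)=\sigma^2(\gamma_i+o(1))\quad(1\le i\le\ell),\qquad\gamma_1>0.
\]
\end{lem}

\begin{proof}
Consider two causally related points of $\{t\le-K,\ 0\le v\le L\}$. Let $r$ be the radius of the later one, $r'$ the radius of the earlier one, and $\vartheta$ the angle between them. Then
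\[
4rr'\sin^2(\vartheta/2)\le L^2+2L(r'-r)_+\le3Lr',
\]
so $\vartheta\lesssim\sqrt{L/K}\ll\sigma^2$. This proves the first claim. It also shows that $J^-(\Sigma)\cap\{v\ge0\}$ lies in the sector $3\Theta$. The past boundary of this region is contained in $\Gamma_0$ and in the initial plane. By the energy inequality, \eqref{eq:sector}, (iii) and \eqref{eq:kick}, we get $\int_\Sigma|\p w|^2\lesssim\sigma^2$. Together with (ii) and the decay of $\nabla\om$, this proves the second claim.

For the last claim, write $e^{\mu_iK}Y_i=e^{-\mu_iv}r^{-1/2}Z_i$ at $t=-K$. Integrate the term $\mu_ih$ by parts in $r$, and use Lemma~\ref{lem:far} to replace $Z_i$ by $g_i$. Poincar\'e's inequality in $r$ gives $\|h(-K)\|\lesssim L\sigma$, and $\p_r\om=O(K^{-2})$ for $r\ge K$. Therefore
\[
e^{\mu_iK}\alpha_i^+(-K)=\int_0^Le^{-\mu_iv}\int\big(\sqrt r\,(w_t+w_r)\big)(-K,(K+v)\te)\cdot g_i\ud\te\ud v+O(K^{-1/2}).
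\]
Apply Proposition~\ref{prop:transport} to $w$ and $g_i$, and call the resulting functions $G^i_v$. Since $w=\bar u$ on $\Gamma_0$, we have $G^1_0=G_0$. On the initial plane, $\mathsf Nw=\mathsf N\bar u+(\mathsf N\tau)f$. By (iii), up to an error of size $O(\sigma^3)$ in $L^1(\mathrm dv)$, the inner integral equals
\[
\varphi(v)\int\zeta\,(\mathsf N\tau)\,G\cdot G_v^i\ud\te.
\]
This is $O(\sigma^2\varphi(v))$. For $i=1$, \eqref{eq:G} and (ii) show that $G-G_0$, $G^1_v-G_0$ and $|G_0|-|g_1|$ are all $O(\sigma^3)$ in $L^2$. Here we used that $g_1$ is tangent at $\om(\infty)$. Hence for $i=1$ the expression is $\gtrsim\sigma^2\varphi(v)$.
\end{proof}

\subsection{Bounded times}

The signal in Lemma~\ref{lem:arrival} has size $\sigma^2$, which is also the a priori size of the quadratic terms in \eqref{eq:weak}. We now show that these terms are in fact $o(\sigma^2)$.

\begin{lem}\label{lem:bounded}
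Fix $t_1\ge0$, and let $m(t)=\|\la x\ra^{-2}h(t)\|$. For small $\sigma$, the map $w$ is smooth on $\cK\cap\{t\le t_1\}$, and $\|\p h\|+m\lesssim_{t_1}\sigma$ there. Moreover $\|h(0)\|\lesssim L\sigma$, and
\begin{equation}\label{eq:signal}
\alpha_i^+(t_1)=\sigma^2e^{\mu_it_1}(\gamma_i+o(1)).
\end{equation}
\end{lem}

\begin{proof}
Constants in this proof may depend on $t_1$.

\emph{Step 1: energy bounds.} For $t\le-1$ and $r\ge|t|$,
\[
|h(t,r\te)|^2\le2|h(t,|t|\te)|^2+2\log\frac r{|t|}\int_{|t|}^r|h_r(t,r'\te)|^2r'\ud r'.
\]
By (ii), $h$ is negligible for $r\le|t|$, and so is its trace on $r=|t|$. Up to negligible terms, we obtain
\[
m\lesssim|t|^{-1}\|\nabla h\|,\qquad\|\la x\ra^{-4}h\|\lesssim|t|^{-3}\|\nabla h\|.
\]
For $t\ge-1$ we use $m(t)\le m(-1)+\int_{-1}^t\|h_t\|$ instead. We integrate \eqref{eq:energy} over $\{v\le v_0\}$, first with $v_0=L$, and apply Gronwall's inequality. This gives, for $-K\le t\le t_1$ and $0\le v_0\le L$,
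\begin{equation}\label{eq:apriori}
\|\p h(t)\|^2+m(t)^2+\int_{\{v=v_0,\ -K\le t\le t_1\}}|\bar\p_-h|^2\ud x\lesssim\sigma^2.
\end{equation}
The energy of $w$ on small discs is therefore less than $\eps_0$, and (C) shows that $w$ stays smooth.

We have $r\log(r/|t|)\le v(1+v)$ for $t\le-1$ and $v\ge0$. The same radial estimate, followed by integration in time on $[-1,t_1]$, gives
\begin{equation}\label{eq:L2}
\|h(t)\|\lesssim L^2\sigma,\qquad\|e^{-\kappa v}h(t)\|_{L^2(B_t\cap\{v\ge0\})}\lesssim_\kappa\sigma\quad(\kappa>0).
\end{equation}
Integrating $h_t$ over $[-L,0]$ and using (ii) gives $\|h(0)\|\lesssim L\sigma$.

\emph{Step 2: $h/\sigma\to0$ in $L^2_{\rm loc}(\R^{1+2})$.} Along any subsequence we may assume that $\Theta$ shrinks to a point $\te_0$, and that $h/\sigma\to\xi$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. By \eqref{eq:perp} and \eqref{eq:weak}, $\xi$ is tangent along $\om$ and $\xi_{tt}+\mathcal J\xi=0$. A point of $J^+(\Sigma)$ satisfies $t+x\cdot\te\ge0$ for some $\te\in2\Theta$. Hence
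\[
\operatorname{supp}\xi\subset\{t+x\cdot\te_0\ge0\}.
\]
Convolve $\xi$ in time with a smooth kernel supported in a short interval of positive times. It suffices to show that the result, still called $\xi$, vanishes. It is a smooth solution with the same support property.

Fix $V>0$. By \eqref{eq:apriori}, $|\bar\p_-\xi|^2+|\bar\p_-\xi_t|^2$ is integrable on $\{t\le-1,\ v\le V\}$. So there are times $s_k\to-\infty$ such that
\[
|s_k|\int_{\{t=s_k,\ v\le V\}}|\bar\p_-\xi|^2+|\bar\p_-\xi_t|^2\ud x\to0.
\]
On each centered circle in this disc, $\xi_t$ is supported in an arc of length $O(\sqrt{V|s_k|})$. Poincar\'e's inequality on these arcs gives $\int|\xi_t|^2\lesssim V|s_k|\int|\slashed\p\xi_t|^2\to0$. Thus the full energy of $\xi(s_k)$ in $\{v\le V\}$ tends to zero. Since $\xi_t\cdot\Box\xi=\xi_t\cdot W\xi$, the argument of Step 1 applies to $\xi$, with constants independent of $k$. Hence $\xi=0$ for $v\le V$, and $V$ is arbitrary.

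\emph{Step 3: a pointwise bound at most times.} Cover $\operatorname{supp}\chi\cap\{-K\le t\le t_1\}$, enlarged by one unit in space, by $O(K^3)$ cylinders of a small universal size. Applying (H) on each of them, we find that the $C^{1/8}$ norm of $h(t)$ on this set has time integral $O(K^3)$. It is therefore $O(K^4)$ outside a set of times of measure $\sigma$. At such a time, we compare $h$ with its mean over a disc of radius $\delta=K^{-40}$. By \eqref{eq:apriori} and \eqref{eq:L2},
\[
|h|\lesssim|\log\delta|^{1/2}\|h\|_{H^1(B_t)}+\delta^{1/8}K^4\le\sigma^{1/2}\qquad\text{on }\operatorname{supp}\chi.
\]

\emph{Step 4: conclusion.} We apply \eqref{eq:weak} with $X=\chi Y_i$, and use \eqref{eq:null} and \eqref{eq:weight}. Up to negligible terms, the change of $e^{-\mu_it}\alpha_i^+$ on $[-K,t_1]$ is bounded by a constant times
\[
\iint e^{-\mu_iv}\la x\ra^{-1/2}|h||\p h||\bar\p_-h|\ud x\ud t+\iint e^{-\mu_iv}\la x\ra^{-5/2}|h|\big(|h|+|\nabla h|\big)\ud x\ud t.
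\]
Both integrals are over $\operatorname{supp}\chi\cap\{v\ge0,\ -K\le t\le t_1\}$, where $\la x\ra\gtrsim\la t\ra$.

In the first integral, the exceptional times of Step 3 contribute $O(\sigma^3)$, because $h$ is bounded. By the Cauchy--Schwarz inequality and \eqref{eq:apriori}, the other times contribute
\[
\lesssim\sigma^{1/2}\Big(\int_{-K}^{t_1}\frac{\sigma^2}{\la t\ra}\ud t\Big)^{1/2}\Big(\int_0^Le^{-\mu_iv}\sigma^2\ud v\Big)^{1/2}\lesssim\sigma^{5/2}\sqrt{\log K}.
\]
In the second integral, \eqref{eq:L2} shows that the region where $t\le-V$ or $v\ge V$ contributes $O(V^{-3/2}\sigma^2)$. The remaining region is bounded, so it contributes $o(\sigma^2)$ by Step 2. Both integrals are therefore $o(\sigma^2)$, and \eqref{eq:signal} follows from Lemma~\ref{lem:arrival}.
\end{proof}

\subsection{Exponential growth}

Let $\gamma=(\gamma_i)_{\mu_i=\mu}$, which is a nonzero vector, and set
\[
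Y=\frac1{|\gamma|}\sum_{\mu_i=\mu}\gamma_iY_i,\qquad\eps(t)=\frac{|\gamma|}{2\mu}\sigma^2e^{\mu t}.
\]

\begin{prop}\label{prop:growth}
There are universal constants $\eta_0,C_0>0$ with the following property. Fix $\eta\in(0,\eta_0]$, and define $t_*$ by $\eps(t_*)=\eta$. For small $\sigma$, the map $w$ is smooth on $\cK\cap\{t\le t_*\}$, and
\[
\|(w-\om-\eta Y,\ w_t-\eta\mu Y)(t_*)\|_{H^1\times L^2(r\le L/4)}\le C_0\eta^{3/2}.
\]
\end{prop}

\begin{proof}
We work on $0\le t\le t_*$, where $t_*\lesssim\sqrt L$ and $\chi$ is independent of time. In both bootstrap arguments below $\|\p h\|$ remains small, so $w$ remains smooth by (C).

\emph{Step 1: the basic inequalities.} Let $H=\chi h$ and $\tilde H=\tilde\chi_0(r/L)h$, and set
\[
\cE(t)=\int_{B_t}|\p h|^2-2\chi^2\Delta\om\cdot h\ud x,\qquad\tilde Q(H)=Q(H^\top)+\|\nabla H^\perp\|_{L^2}^2.
\]
We have $|\Delta\om\cdot h|\le C|\nabla\om|^2|h|^2$. By \eqref{eq:energy} and Lemma~\ref{lem:bounded},
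\begin{equation}\label{eq:E}
\cE(t)\lesssim\sigma^2+L^{-4}\int_0^t\|h\|\|h_t\|,\qquad\|\p h\|^2\le\cE+C\big\||\nabla\om|h\big\|^2.
\end{equation}
Pointwise, $|\nabla h|^2\ge|\nabla H|^2-CL^{-2}|h|^2$. The normal part of $\nabla H^\top$ is $O(|H^\top|)$, and the tangent part of $\nabla H^\perp$ is $O(|H^\perp|)$. So \eqref{eq:perp} gives
\[
|\nabla H^\top\cdot\nabla H^\perp|+\big|2\chi^2\Delta\om\cdot h-\Delta\om\cdot A(\om)(H^\top,H^\top)\big|\le C|h|^2(|h|+|\nabla h|).
\]
By Sobolev's inequality,
\begin{equation}\label{eq:coer}
\|H_t\|^2+\|\tilde H_t\|^2+\tilde Q(H)\le\cE+CL^{-2}\|h\|^2+C\|h\|_{H^1(B_t)}^3.
\end{equation}
Up to negligible terms, \eqref{eq:weak} gives
\begin{equation}\label{eq:modes}
|(\alpha_i^\pm)'\mp\mu_i\alpha_i^\pm|\lesssim\|\p h\|^2+m^2.
\end{equation}
Define $a$ and $\alpha^\pm$ as $a_i$ and $\alpha_i^\pm$, with $Y$ in place of $Y_i$. Elliptic estimates give $\|Y\|_{C^1}\le C$. So, again up to negligible terms,
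\begin{equation}\label{eq:top}
|(\alpha^\pm)'\mp\mu\alpha^\pm|\le C\big(\|\p h\|^2+\|h\|^2\big).
\end{equation}

\emph{Step 2: up to the time $t_0$ at which $\eps(t_0)=\sigma^{2/3}$.} We claim that
\begin{equation}\label{eq:boot}
\|h_t\|\le A_1\sigma+A_2\eps\qquad\text{on }[0,t_0],
\end{equation}
for large constants $A_1,A_2$ depending on $\om$ and $\gamma$. Suppose that this holds on $[0,t]$. For small $\sigma$, integration in time and \eqref{eq:E} give
\[
\|h\|\lesssim L\sigma+A_2\eps,\qquad\cE\lesssim\sigma^2+L^{-2}\eps^2,\qquad\|\p h\|+m\lesssim A_1\sigma(1+t)+A_2\eps.
\]
Hence the right side of \eqref{eq:coer} is $\lesssim\sigma^2+A_2^2L^{-2}\eps^2$. We integrate \eqref{eq:modes}, starting from $\alpha_i^+(0)=O(\sigma^2)$ and $\alpha_i^-(0)=O(\sigma)$. Since $\eps^2\le\sigma^{4/3}$, we obtain
\begin{equation}\label{eq:alpha}
|\alpha_i^+|\lesssim A_1^2\sigma^2e^{\mu_it}+A_2^2\eps^2,\qquad|\alpha_i^-|\lesssim\sigma.
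\end{equation}
Now $\tilde Q(H)\ge-\sum\mu_i^2a_i^2$. So \eqref{eq:coer} gives $\|h_t\|\lesssim\sigma+A_1^2\eps$ for small $\sigma$, with a constant independent of $A_1$ and $A_2$. Choosing first $A_1$ and then $A_2$ large proves \eqref{eq:boot}. From now on we absorb $A_1,A_2$ into the implicit constants.

If $\mu_i<\mu$, then $\alpha_i^+(t_0)=o(\eps(t_0))$ by \eqref{eq:alpha}. If $\mu_i=\mu$, we integrate \eqref{eq:modes} from a fixed time $t_1$ and use \eqref{eq:signal}:
\[
\big|\sigma^{-2}e^{-\mu t_0}\alpha_i^+(t_0)-\gamma_i\big|\lesssim o(1)+\int_{t_1}^\infty e^{-\mu t}(1+t)^2\ud t.
\]
Since $t_1$ is arbitrary, the left side tends to zero.

Let $k=H-\sum a_iY_i$, with norms of $k$ taken on $\R^2$. Then $\tilde Q(k)\ge0$, and
\[
\|H_t\|^2+\tilde Q(H)=\|k_t\|^2+\tilde Q(k)+\sum\alpha_i^+\alpha_i^-.
\]
Thus \eqref{eq:coer} and \eqref{eq:alpha} give $\|k_t\|^2+\|\tilde H_t\|^2\lesssim\sigma^2+\sigma\eps+L^{-2}\eps^2$. Integrating from $t=0$, we find $\|k\|+\|\tilde H\|=o(\eps)$ at time $t_0$.

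Set $j=H-aY$, with norms on $\R^2$, and $\varrho=(\|j\|^2+\|\tilde H\|^2)^{1/2}$. We have shown that at time $t_0$
\begin{equation}\label{eq:t0}
\alpha^+=2\mu\eps(1+o(1)),\qquad|\alpha^-|\lesssim\sigma,\qquad\varrho=o(\eps),\qquad\cE\lesssim L^{-2}\eps^2.
\end{equation}

\emph{Step 3: from $t_0$ to $t_*$.} Suppose that $\|h\|\le2\eps$ and $\cE\le\eps^2$ on $[t_0,t]$. By \eqref{eq:E}, $\|\p h\|\le C\eps$ and $\cE\lesssim L^{-2}\eps^2$. By \eqref{eq:top}, \eqref{eq:t0} and $\mu\ge\mu_0$,
\[
|\alpha^+-2\mu\eps|\le C\eps^2+o(1)\eps,\qquad|\alpha^-|\le C\eps^2+O(\sigma).
\]
Since $\sigma\ll L^{-2}\eps$, inequality \eqref{eq:coer} yields
\begin{equation}\label{eq:j}
\|j_t\|^2+\|\tilde H_t\|^2+\tilde Q(j)\le C\eps^3+O(L^{-2})\eps^2.
\end{equation}
We have $\tilde Q(j)\ge-\mu^2\|j\|^2$, and the discs $B_t$ shrink. Hence $\varrho'\le\mu\varrho+C\eps^{3/2}+O(L^{-1})\eps$. Using $\eps'=\mu\eps$ and $t_*\lesssim\sqrt L$, we conclude that
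\[
\varrho\le C\eps^{3/2}+o(1)\eps.
\]
Therefore $\|h\|\le|a|+\varrho\le(1+C\sqrt{\eta_0}+o(1))\eps$. This closes the bootstrap for a small universal $\eta_0$.

Finally, $\|\nabla j\|^2\le2\tilde Q(j)+C\|j\|^2$. So \eqref{eq:j} gives $\|j\|_{H^1}+\|j_t\|\le C\eps^{3/2}+o(1)\eps$. At $t=t_*$, this and the bounds for $\alpha^\pm$ prove the proposition.
\end{proof}

\section{Emission of radiation}\label{sec:emit}

The field $Y$ of Proposition~\ref{prop:growth} satisfies $\mu_0^2\le\la WY,Y\ra\lesssim\|Y\|_{L^\infty}^2$. Hence $|Y(x_0)|\ge c_0$ at some point $x_0$, with $c_0>0$ universal. Let $\cT$ be the set of triples $(\om,Y,\mu)$ in which $\om$ is a harmonic sphere and
\[
|\nabla\om|\le1,\quad E(\om)\le E_1,\quad\mu\ge\mu_0,\quad\mathcal JY=-\mu^2Y,\quad\|Y\|_{L^2}\le1,\quad|Y(0)|\ge c_0.
\]
By elliptic estimates, $\cT$ is compact in $C^\infty_{\rm loc}\times C^\infty_{\rm loc}\times\R$. In the following lemma $K$ is a new parameter, unrelated to $\sigma$.

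\begin{lem}\label{lem:emit}
There is a universal constant $K_*$ with the following property. For each $(\om,Y,\mu)\in\cT$ there are $\eta\in(0,\eta_0]$, $K\in[K_0,K_*]$ and $R\in[1,K]$ such that, with $K'=100K/\beta$, the following holds. If a wave map $w$ has smooth data on $\{t=R,\ r\le3K'\}$ with
\begin{equation}\label{eq:close}
\|(w-\om-\eta Y,\ w_t-\eta\mu Y)(R)\|_{H^1\times L^2(r\le3K')}\le C_0\eta^{3/2},
\end{equation}
then $w$ is smooth on $\{R\le t\le K',\ t\le r\le3K'-t\}$, and
\[
I_t(w)>2C_1K^{-1/16}\qquad\text{for }K\le t\le K'.
\]
\end{lem}

\begin{proof}
We fix a triple and prove the statement with $2C_0$ in place of $C_0$, without an upper bound on $K$. The same $\eta,K,R$ then work with $C_0$ for all nearby triples, and a finite cover of $\cT$ provides $K_*$. Constants below depend on the triple, but not on $R$ or $\eta$.

We take $R$ large, then $\eta$ small, and we set $K=\eta^{-17}$ and $\kappa=\eta e^{-\mu R}$. Let $h=w-\om$, and take norms over $\{t\le r\le3K'-t\}$. By Lemma~\ref{lem:far}, $\|h(R)\|_{H^1}+\|h_t(R)\|\lesssim\kappa$. By \eqref{eq:energy}, $\frac{\mathrm d}{\mathrm dt}\|\p h\|\lesssim t^{-4}\|h\|$, and also $\frac{\mathrm d}{\mathrm dt}\|h\|\le\|h_t\|$. Hence
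\[
\|\p h(t)\|\lesssim\kappa,\qquad\|h(t)\|\lesssim\kappa t,\qquad\int_R^{K'}\!\!\int_{t\le r\le t+1}|\bar\p_+h|^2\ud x\ud t\lesssim\kappa^2.
\]
The last bound comes from the fluxes through the cones $r=t+v$, $0\le v\le1$. Smoothness follows from (C).

Let $g$ be the far field of $Y$, and set
\[
F(t)=\int_0^1\!\!\int\big(\sqrt r\,(h_t-h_r)\big)(t,(t+v)\te)\cdot g\ud\te\ud v.
\]
By \eqref{eq:close} and Lemma~\ref{lem:far},
\[
F(R)=\kappa\big(2(1-e^{-\mu})\|g\|_{L^2}^2+O(R^{-1/2})\big)+O(\eta^{3/2}).
\]
To differentiate $F$ we use the identity
\[
(\p_t+\p_r)\big(\sqrt r\,(h_t-h_r)\big)=\sqrt r\,\Box h+r^{-3/2}\p_\te^2h+\tfrac12r^{-1/2}(h_t+h_r).
\]
We integrate by parts once in $\te$ and apply \eqref{eq:null} and \eqref{eq:box}. This gives
\[
|F'(t)|\lesssim\big(t^{-1}+\kappa t^{-1/2}\big)\|\bar\p_+h(t)\|_{L^2(t\le r\le t+1)}+\kappa t^{-2}.
\]
Therefore $|F(t)-F(R)|\lesssim\kappa R^{-1/2}+\kappa^2\sqrt{\log K'}$ on $[R,K']$. Since $g\ne0$, we get $F(t)\gtrsim\kappa$ for $R$ large and $\eta$ small. For $t\ge K$, replacing $h$ by $w$ in $F$ costs $O(K^{-3/2})$. Hence $I_t(w)\gtrsim\eta e^{-\mu R}$, which exceeds $2C_1K^{-1/16}=2C_1\eta^{17/16}$ for small $\eta$.
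\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

For a frame $\Phi$ and a number $K$, let $T_{\Phi,K}$ be the original time that corresponds to $\tau=100K$.

\begin{defn}
A \emph{shell} of $u\in\cD$ is a pair $(\Phi,K)$, where the vertex of $\Phi$ lies at a positive time, such that
\[
K_0\le K\le K_*,\qquad T_{\Phi,K}<T_+(u),\qquad I_K(u\circ\Phi)>2C_1K^{-1/16}.
\]
\end{defn}

By Lemma~\ref{lem:stab}, the set of data having a given shell is open. For $T\ge T_{\Phi,K}$, let $\cR_\Phi(T)$ be the section of $\Phi(\{0\le r-t\le1\})$ at time $T$. If $\Phi$ has vertex $(t_0,x_0)$ and scale $\lambda$, this is a ring of area $\simeq\lambda(T-t_0)$. Corollary~\ref{cor:persist} and scaling give a universal $c_1>0$ such that each shell of $u$ satisfies
\begin{equation}\label{eq:shell}
\int_{\cR_\Phi(T)}|\p u(T)|\ud x\ge c_1|\cR_\Phi(T)|^{1/2}\qquad\text{for }T_{\Phi,K}\le T<T_+(u).
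\end{equation}
We call two shells $(\Phi,K)$ and $(\tilde\Phi,\tilde K)$ \emph{separated} if
\[
|\cR_\Phi(T)\cap\cR_{\tilde\Phi}(T)|\le\frac{c_1^2}{4E_1}|\cR_\Phi(T)|^{1/2}|\cR_{\tilde\Phi}(T)|^{1/2}\qquad\text{for all }T\ge\max(T_{\Phi,K},T_{\tilde\Phi,\tilde K}).
\]
This condition does not involve the solution.

\begin{lem}\label{lem:count}
A solution has at most $4E_1/c_1^2$ pairwise separated shells.
\end{lem}

\begin{proof}
Suppose that there are $N$ of them, and choose $T<T_+(u)$ such that \eqref{eq:shell} holds for all of them. Let $f_i$ be the indicator functions of the rings at time $T$, normalized in $L^2$. Then
\[
N^2c_1^2\le\|\p u(T)\|_{L^2}^2\Big\|\sum f_i\Big\|_{L^2}^2\le2E_1\Big(N+\frac{N^2c_1^2}{4E_1}\Big).\qedhere
\]
\end{proof}

\begin{prop}\label{prop:step}
There is a universal $c_*>0$ with the following property. Suppose that $u$ does not scatter forward in time. Then there is a sequence $u^\sigma\to u$ in $\cD$, with the same initial position as $u$, for which one of the following holds.
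\begin{enumerate}
\item[(a)] Each $u^\sigma$ has a shell which, for small $\sigma$, is separated from any given shell of $u$.
\item[(b)] $T_+(u^\sigma)<\infty$. If in addition $T_+(u)<\infty$, then $E^*(u^\sigma)\ge E^*(u)+c_*$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $u^\sigma$ be defined by \eqref{eq:kick}. By \eqref{eq:cost} it converges to $u$. We pass to subsequences freely.

\emph{Case 1: \eqref{eq:reg} holds.} Translate $\om$ and $Y$ by $x_0$ to obtain a triple in $\cT$, and let $\eta,K,R$ be given by Lemma~\ref{lem:emit}. Apply Proposition~\ref{prop:growth} with this $\eta$, and set
\[
\Phi^\sigma(t,x)=\Phi_n(t+t_*-R,\ x+x_0).
\]
For small $\sigma$, the map $u^\sigma\circ\Phi^\sigma$ satisfies \eqref{eq:close}. By condition (i) of Section~\ref{sec:kick}, the vertices and scales of $\Phi^\sigma$ still satisfy \eqref{eq:param}.

Suppose first that $T_+(u^\sigma)>T_{\Phi^\sigma,K}$. Then $(\Phi^\sigma,K)$ is a shell of $u^\sigma$. Let $\Phi$ be the frame of a shell of $u$, with scale $\lambda$. If $T_+(u)<\infty$, the vertex of $\Phi^\sigma$ is eventually later than that of $\Phi$. Hence $|\cR_{\Phi^\sigma}(T)|/|\cR_\Phi(T)|\lesssim\lambda_n/\lambda\to0$, uniformly in $T$. If $T_+(u)=\infty$, the point $\Phi^\sigma(-1,0)$ is eventually in the interior of $J^+(\Phi(0,0))$, and the two rings are disjoint. In both situations (a) holds.

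Suppose instead that $T_+(u^\sigma)\le T_{\Phi^\sigma,K}$. Set
\[
P^\sigma=\Phi^\sigma(\{t=K',\ K'\le r\le K'+1\}).
\]
On this annulus $\tau\ge\beta K'=100K$, so $P^\sigma$ lies at or after the time $T_+(u^\sigma)$. By Lemma~\ref{lem:emit}, $P^\sigma\subset\cU(u^\sigma)$. By the same lemma and \eqref{eq:Ibound}, the energy flux of $u^\sigma$ through $P^\sigma$ is $\gtrsim K_*^{-1/8}$.

\emph{Case 2: \eqref{eq:reg} fails.} Fix $R_0$ such that the disc $r\le R_0$ contains half of the energy of $\om$, and set
\[
P^\sigma=\Phi_n(\{t=-R_0,\ r\le R_0\}).
\]
This disc lies in $\{v\le0\}$, where $u^\sigma=u$. Hence $P^\sigma\subset\cU(u^\sigma)$, and the energy flux through $P^\sigma$ is $\gtrsim E_0(M)$. Since $\tau\ge-2R_0$ on the disc and \eqref{eq:reg} fails, $P^\sigma$ lies after the time $T_+(u^\sigma)$ for small $\sigma$.

\emph{Conclusion.} In the two situations where we defined $P^\sigma$, we have $T_+(u^\sigma)<\infty$. Let $\Omega^\sigma$ be the section of $J^-(P^\sigma)$ at time $T_+(u^\sigma)$. It is contained in $\cU(u^\sigma)$. By the energy inequality it carries energy at least $2c_*$, with $c_*$ universal.

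Assume that $T_+(u)<\infty$. By \eqref{eq:param} and (i), the sets $P^\sigma$ shrink to $(T_+(u),x_*)$. Together with the lower semicontinuity of $T_+$, this gives $T_+(u^\sigma)\to T_+(u)$. So $\Omega^\sigma$ shrinks to $x_*$. Let $\Omega$ be a compact set with $\{T_+(u)\}\times\Omega\subset\cU(u)$, on which the energy of $u(T_+(u))$ exceeds $E^*(u)-c_*$. Then $x_*\notin\Omega$, so $\Omega$ and $\Omega^\sigma$ are disjoint for small $\sigma$. A neighborhood of $\{T_+(u)\}\times\Omega$ is covered by finitely many backward cones contained in $\cU(u)$. By Lemma~\ref{lem:stab}, for small $\sigma$ the set $\{T_+(u^\sigma)\}\times\Omega$ lies in $\cU(u^\sigma)$ and carries energy greater than $E^*(u)-c_*$. Adding the energy on $\Omega^\sigma$ proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\cO$ be a nonempty open subset of $\{u\in\cD:E(u)<E_1\}$. By Lemma~\ref{lem:count}, there is a largest number $N\ge0$ such that some element of $\cO$ has $N$ pairwise separated shells. Let $\cO'$ be the set of elements of $\cO$ that have $N$ pairwise separated shells. It is open and nonempty. We claim that all its elements scatter forward in time.

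If we apply Proposition~\ref{prop:step} to an element of $\cO'$, then for small $\sigma$ the datum $u^\sigma$ lies in $\cO'$ and retains the same $N$ shells. Alternative (a) would give $N+1$ pairwise separated shells. So (b) must hold.

Suppose that some element of $\cO'$ blows up in finite time. Choose one for which $E^*$ is within $c_*/2$ of its supremum over all such elements. Alternative (b) contradicts this choice. Hence $T_+=\infty$ on $\cO'$. But then (b) is impossible for every element of $\cO'$, and so all of them scatter.

Thus the interior of the set of forward scattering data is dense in $\{E<E_1\}$. Since $E_1<E_s(M)$ is arbitrary, it is dense in $\{E<E_s(M)\}$. Intersecting this open set with its image under time reversal proves the first statement. The perturbations in Proposition~\ref{prop:step} do not change $u_0$. The same argument therefore applies to relatively open sets of data with a prescribed initial position.
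\end{proof}

\appendix

\section{Almost parallel fields}\label{app:frames}

We prove Lemma~\ref{lem:section}. We start with a standard form of H\'elein's construction of Coulomb frames \cite{He}. The constants do not depend on the shape of the rectangle.

\begin{lem}\label{lem:coulomb}
There is $\eps_1>0$ with the following property. Let $U$ be a smooth map from a closed rectangle $P$ to $M$, with $\mathsf e=\int_P|\nabla U|^2\le\eps_1$. Then there is an orthonormal tangent frame $(e_a)$ along $U$, of class $H^1$, such that $\sum_a\|De_a\|_{L^2(P)}\lesssim\mathsf e$.
\end{lem}

\begin{proof}
For $0<z\le1$, let $P_z$ be the rectangle $P$ shrunk by the factor $z$. Let $n(z)$ be the minimum of $(\sum_a\|De_a\|_{L^2(P_z)}^2)^{1/2}$ over all $H^1$ frames. Rescaling $P_z$ to $P$ gives a family of maps which is continuous in $C^1$ and tends to a constant as $z\to0$. Hence $n$ is continuous, and $n(z)\to0$ as $z\to0$.

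For a minimizing frame, the Euler--Lagrange equation gives $\nabla e_a\cdot e_{a'}=\nabla^\perp\psi_{aa'}$ with $\psi_{aa'}\in H^1_0(P_z)$. The function $\Delta\psi_{aa'}$ is a sum of Jacobians of components of $e_a$ and $e_{a'}$. Wente's inequality holds on $P_z$ with the constant of the disc, by conformal invariance \cite{He}. Since $|\nabla e_a|\lesssim|De_a|+|\nabla U|$, it gives $n(z)\le C(n(z)^2+\mathsf e)$. For small $\eps_1$, continuity implies $n(1)\le2C\mathsf e$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:section}]
We first make a bi-Lipschitz change of the variable $\rho$, depending on $\te$, which is the identity near $\rho=\rho_0$ and moves points by $O(1)$. It preserves the direction of $\p_\rho$, and hence the estimates to be proved. In this way we may assume that $\rho_1=\rho_0+J+2$ for an integer $J\ge0$.

For $0\le j\le J$, divide $\bS^1$ into equal dyadic arcs $I$ of length $\delta_j\simeq e^{-(\rho_0+j)/4}$, with $\delta_j$ nonincreasing. Set $P_{j,I}=[\rho_0+j,\rho_0+j+2]\times I$. Call this rectangle \emph{good} if $\int_{P_{j,I}}|\nabla U|^2\le\delta_j^{1/2}$. The bad arcs of level $j$ have total length $O(\delta_j^{1/2})$. On each good rectangle choose a frame $e^{j,I}$ by Lemma~\ref{lem:coulomb}. Since the bound in that lemma is quadratic in $\nabla U$,
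\begin{equation}\label{eq:sumframes}
\sum_{I\text{ good}}\|De^{j,I}\|_{L^2}^2\lesssim\delta_j^{1/2}\sum_I\int_{P_{j,I}}|\nabla U|^2\lesssim\delta_j^{1/2}.
\end{equation}

We define fields $s_j$ inductively. On bad rectangles we set $s_j=0$. On good ones we set $s_j=\sum_ac_a^{j,I}e_a^{j,I}$, with constant coefficients chosen as follows. For $j=0$, $c_a^{0,I}$ is the mean of $g\cdot e_a^{0,I}$ over $\{\rho_0\}\times I$. For $j\ge1$, $c_a^{j,I}$ is the mean of $s_{j-1}\cdot e_a^{j,I}$ over $[\rho_0+j,\rho_0+j+1]\times I$. By induction, $|s_j|\le\|g\|_{L^\infty}\lesssim1$.

On the last rectangle, $|\nabla(s_{j-1}\cdot e_a^{j,I})|\lesssim|Ds_{j-1}|+|De_a^{j,I}|$. Poincar\'e's inequality, \eqref{eq:sumframes} and the bound on the bad arcs give
\[
\|s_j-s_{j-1}\|^2_{L^2([\rho_0+j,\rho_0+j+1]\times\bS^1)}\lesssim\delta_j^{1/2}.
\]
The trace form of Poincar\'e's inequality on the squares $[\rho_0,\rho_0+\delta_0]\times I$ shows that the good arcs contribute $O(\delta_0)$ to $\|s_0(\rho_0)-\Pi(U(\rho_0))g\|_{L^2}^2$. The bad arcs contribute $O(\delta_0^{1/2})$.

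Choose cutoffs $\phi_j(\te)\in[0,1]$ which vanish near the endpoints of the arcs of level $j$, equal $1$ outside a set of length $O(\delta_j^{1/2})$, and satisfy $|\phi_j'|\lesssim\delta_j^{-3/2}$. Let $\zeta_j(\rho)$ be a partition of unity with bounded derivatives, subordinate to the intervals $[\rho_0+j,\rho_0+j+2]$. Set
\[
s=\sum_j\zeta_j\phi_js_j.
\]
This field has the required trace at $\rho_0$. On $[\rho_0+j,\rho_0+j+1]\times\bS^1$ we have
\[
D_\rho s=\zeta_{j-1}\phi_{j-1}D_\rho s_{j-1}+\zeta_j\phi_jD_\rho s_j+\zeta_j'\,(\phi_js_j-\phi_{j-1}s_{j-1}),
\]
where only the middle term is present if $j=0$. Hence, on this set,
\[
\|D_\rho s\|_{L^2}\lesssim\delta_j^{1/4}\simeq e^{-(\rho_0+j)/16},\qquad\|D_\te s\|_{L^2}\lesssim\delta_j^{-3/2}\simeq e^{3(\rho_0+j)/8}.\qedhere
\]
\end{proof}

\section{Asymptotics of eigenfields}\label{app:far}

We prove Lemma~\ref{lem:far} by a frequency argument of the kind introduced by Agmon and Nirenberg \cite{AN}. Constants depend on $\om$ and $Y$, and $r$ is large.

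Use an orthonormal frame along $\om$ obtained by radial parallel transport from the point at infinity. It is smooth in the variable $x/|x|^2$. It differs from a constant frame by $O(r^{-1})$ and has gradient $O(r^{-2})$, so it suffices to prove the lemma for the components of $Y$. In this frame $D_r=\p_r$ and $D_\te=\p_\te+O(r^{-2})$. The function $y=\sqrt r\,Y$, with values in $L^2(\bS^1)$, solves
\[
y''=\mu^2y+r^{-2}B(r)y,\qquad B(r)=-D_\te^2-\tfrac14+O(r^{-2}).
\]
Here $B$ is self-adjoint, and $|\la B'y,y\ra|\lesssim r^{-3}\|y\|_{H^1(\bS^1)}^2$.

The function $P=\|y\|^2$ is convex and integrable, hence nonincreasing. It is positive by unique continuation \cite{Ar}. Define
\[
\nu=-\frac{P'}{2P}\ge0,\qquad\delta=\frac{\|y'\|^2}P-\nu^2\ge0,\qquad\mathsf b=\frac{\la By,y\ra}P,\qquad\phi=\mathsf b-r^2\delta.
\]
Then $\|y\|_{H^1}^2\simeq(\mathsf b+C)P$ for a suitable constant $C$. Set also
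\[
F=\la(\mu^2+r^{-2}B)y,y\ra-\|y'\|^2=P(\mu^2-\nu^2+r^{-2}\phi).
\]
Direct computation gives
\begin{gather}
\nu'=\nu^2-\mu^2-\delta-r^{-2}\mathsf b,\qquad F'=-2r^{-3}\mathsf bP+r^{-2}\la B'y,y\ra,\label{eq:nu}\\
\phi'=-(4\nu r^2+2r)\delta+\frac{\la B'y,y\ra}P\le-4\nu r^2\delta+Cr^{-3}(1+\phi_+).\label{eq:phi}
\end{gather}
In the last inequality we substituted $\mathsf b=\phi+r^2\delta$. By \eqref{eq:phi}, $\phi$ is bounded above.

We have $F'\le Cr^{-3}P$, and $F$ is integrable because $Y\in H^1$. Since $P$ is nonincreasing, it follows that $F\ge-Cr^{-2}P$. Hence $\nu^2\le\mu^2+Cr^{-2}$. In the other direction, $z=\mu-\nu$ satisfies $z'\ge\mu z-Cr^{-2}$ wherever $z\ge0$. Since $z\le\mu$, this forces $z\lesssim r^{-2}$. Therefore
\[
\nu=\mu+O(r^{-2}),
\]
and $\|Z\|^2=e^{2\mu r}P$ has a finite positive limit.

Integrating the first equation in \eqref{eq:nu} over $[R,R+1]$ gives
\begin{equation}\label{eq:avg}
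\int_R^{R+1}\big(r^2\delta+|\mathsf b|\big)\ud r\lesssim1.
\end{equation}
Thus $\phi$ is bounded below along a sequence $r\to\infty$, and \eqref{eq:phi} gives $\int^\infty r^2\delta\ud r<\infty$. Since $\|Z'\|^2=\|Z\|^2(\delta+(\nu-\mu)^2)$, we obtain $\int^\infty r^2\|Z'\|^2\ud r<\infty$. So $Z$ converges in $L^2(\bS^1)$ to some $g\ne0$, with $\|Z-g\|^2\lesssim1/r$. By \eqref{eq:avg}, $Z$ is bounded in $H^1(\bS^1)$ along a sequence, and therefore $g\in H^1$. Finally, the $L^2$ norm of $Y$ on a unit disc at distance $r$ from the origin is $O(r^{-1/2}e^{-\mu r})$. Interior elliptic estimates give the pointwise bound. \qed

\end{document}
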